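# A remark on positively curved sphere bundles over the 2-sphere

Claude

*Autonomous unpublished manuscript*

In the present paper we construct, for every $m\ge1$, metrics of positive sectional curvature on $S^2\times S^{4m-1}$ for which the projection onto $S^2$ is a Riemannian submersion with arbitrarily small fibers. Thus the dimension of the fiber of a positively curved Riemannian submersion cannot be bounded in terms of the dimension of the base. Moreover, positively curved manifolds of arbitrarily high dimension collapse to a surface.

The starting point is Taimanov's question [Ta] whether the fibrations $W^7\to\mathbf CP^2$ and $B^{13}\to\mathbf CP^4$ of the Aloff–Wallach and Berger spaces begin an infinite series of positively curved bundles. We show at the end that the strong form of his conjecture, a tower of totally geodesic embeddings, is false. We do not decide whether his particular bundles exist: ours have base $\mathbf CP^1$.

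We denote by $L_q$ and $R_q$ the left and right multiplications by a quaternion $q$ on $V=\mathbf H^m$. Real $m\times m$ matrices act on $V$ and commute with them, and $e_{ab}$ are the matrix units. For a skew-symmetric operator $B$ and a bivector $E=x\wedge X$ we put $\langle B,E\rangle=\langle Bx,X\rangle$.

We begin with a list of what is known.

**1) Manifolds.**

1.1) Until recently, all known simply connected examples other than the rank one symmetric spaces had dimension 6, 7, 12, 13 or 24.

1.2) In 2026 positive curvature was found on $S^2\times S^2$ [BH], on $S^2\times S^3$ [GFL], on further products of spheres including $S^7\times S^7$ [LP] and $S^{15}\times S^{15}$ [P1], and on exotic spheres in infinitely many dimensions [G].

**2) Riemannian submersions $F\to M\to B$ with $M$ closed and positively curved.**

2.1) If the fibers are totally geodesic, then the submersion is fat and $\dim F<\dim B$. Petersen and Wilhelm conjectured this inequality in general, and it holds for all the classical examples [GR].

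2.2) Counterexamples with $\dim F=\dim B$ are given in [CGS] and [LP]. Over $S^2$ there are examples with $\dim F=3$ [J] and with $\dim F=5$ [P2]. These are the closest results to ours that we have found in the literature.

2.3) There are upper bounds for $\dim F$ which involve the geometry of $B$ and the minimum of the curvature of $M$ [GG]. The examples above leave open whether there is a bound in terms of $\dim B$ alone.

Now we turn to the construction. It rests on three general propositions.

Let $g$ be a metric on the oriented sphere $S^2$ with Gauss curvature $K>0$, and let $J$ be the rotation by $\pi/2$. Let $\mathcal V\to S^2$ be a Euclidean vector bundle of rank at least 3, with a metric connection $\nabla$ and curvature $\Omega=R^\nabla(Y,JY)$, $|Y|=1$.

Denote by $\mathcal X$ the compact space of pairs $(Y,E)$, where $Y$ is a unit vector tangent at $y\in S^2$ and $E=x\wedge X$ with $x,X\in\mathcal V_y$ orthonormal. The geodesic flow and parallel transport define a flow on $\mathcal X$. A dot denotes the derivative along this flow.

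A function on $\mathcal X$ is called *linear* (*quadratic*) if it comes from a smooth field of linear (quadratic) forms on $\Lambda^2\mathcal V$. In particular, such a function does not depend on $Y$. Put
$$f=\langle\Omega,E\rangle,\qquad Q=f^2-\dot f^{\,2}/K .$$

For a quadratic function $H$ and small $t>0$, let $g_t$ be the following metric on the unit sphere bundle of $\mathcal V$. The horizontal spaces are those of $\nabla$ and carry the metric $g$. A vertical vector $X$ at $x$ has squared length $t^2(|X|^2+t^2H(x\wedge X))$. The projection is a Riemannian submersion.

The first proposition is a form of a criterion of Tapp [T1], which extends [SW] and [CDR]. We include the proof.

**Proposition 1.** *If $Q-2\ddot H>0$ on $\mathcal X$, then $g_t$ has positive sectional curvature for all small $t>0$.*

*Proof.* The O'Neill tensor of the horizontal distribution is $O(t)$, and the second fundamental form of the fibers is $O(t^2)$. Horizontal derivatives keep these orders, and a vertical derivative loses one power of $t$.

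Let $Y,N$ be orthonormal horizontal vectors and $U,W$ orthonormal vertical vectors at $x$. Evaluate $f$ and $H$ at $Y$ and at the unit bivector proportional to $x\wedge U$. The Gray–O'Neill formulas [Be, 9.28] give
$$\sec(Y,N)=K+O(t^2),\qquad \sec(U,W)=t^{-2}+O(1),$$
$$\sec(Y,U)=t^2\left(\tfrac14f^2-\tfrac12\ddot H\right)+O(t^4),\qquad R(Y,N,Y,U)=\pm\tfrac t2\dot f+O(t^3).$$
Components with exactly one horizontal entry are $O(t)$, and those with exactly two are $O(1)$.

Diagonalizing the horizontal projection, we find in any 2-plane an orthonormal basis $c_1Y+s_1W$, $s_2N+c_2U$. Its bivector is
$$a\,Y\wedge N+b\,W\wedge U+c\,Y\wedge U+d\,W\wedge N,\qquad ab=cd .$$
By symmetry we may assume $|d|\le|c|$, so that $d^2\le|cd|=|ab|$. With $b'=b/t$ and $c'=tc$, the curvature of the plane equals
$$Ka^2\pm\dot f\,ac'+\left(\tfrac14f^2-\tfrac12\ddot H\right)c'^2+b'^2+O(t)\,(a^2+b'^2+c'^2).$$
The main part is positive definite exactly when $Q-2\ddot H>0$. Compactness completes the proof. ∎

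We do not construct $H$ explicitly. Call a probability measure $\nu$ on $\mathcal X$ *stationary* if $\int\ddot H\,d\nu=0$ for all quadratic $H$.

**Proposition 2.** *If $\int Q\,d\nu>0$ for every stationary $\nu$, then $Q-2\ddot H>0$ for some quadratic $H$.*

*Proof.* Otherwise the affine subspace $\{Q-2\ddot H\}$ of $C(\mathcal X)$ misses the open cone of positive functions. A separating functional, given by the Hahn–Banach theorem, is after normalization a stationary measure with $\int Q\,d\nu\le0$. ∎

Below, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and the inner product of $L^2(\nu)$. If $\nu$ is stationary and $a,b$ are linear functions, then
$$(\ddot a,b)+2(\dot a,\dot b)+(a,\ddot b)=0,\qquad\text{and so}\qquad\|\dot a\|^2=-(a,\ddot a).\tag{1}$$
The same holds for linear functions with values in a Euclidean vector bundle, differentiated by any metric connection.

**Proposition 3.** *Let $M$ be a real $N\times N$ matrix and $c$ a row vector which annihilates no complex eigenvector of $M$. There is a constant $C=C(M,c)$ with the following property. If $\nu$ is stationary and $u$ is a column of $N$ linear functions, scalar or vector valued, such that $\ddot u=\omega^2Mu+\rho$ with $\omega>0$, then*
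$$\|u\|+\omega^{-1}\|\dot u\|\le C\left(\|cu\|+\omega^{-2}\|\rho\|\right).$$

*Proof.* Rescale time so that $\omega=1$. By (1) it suffices to bound $\|u\|$. Suppose there is a sequence of data with $\|u\|=1$, $\|cu\|\to0$ and $\|\rho\|\to0$. Then $\|\dot u\|$ and $\|\ddot u\|$ are bounded.

If $\|bu\|\to0$ for a row vector $b$, then $\|b\dot u\|\to0$ by (1). Applying (1) to the functions $bu$ and $bMu$, we get $\|bMu\|\to0$. Hence $\|cM^lu\|\to0$ for all $l$.

The common kernel of the rows $cM^l$ is $M$-invariant and contains no eigenvector, so it is zero. Therefore $\|u\|\to0$, a contradiction. ∎

This is the Kalman–Hautus observability condition, used as in the theory of hypocoercivity [V].

Now we define the metric on the base and the connection. They depend on three small positive numbers $\varepsilon,\tau,\eta$, which will be chosen in this order. Put
$$\kappa=\tau^2,\qquad\vartheta=\tau^3,\qquad\delta=\eta^{5/2}.$$

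Let $S^2\subset\mathbf R^3$ be the unit sphere and $h(y)=y_3$. For a covector at $y$, let $\mu\in\mathbf R^3$ be its angular momentum, that is, its values on the three rotation fields $s_1,s_2,s_3$. The metric $g$ is defined by requiring that the squared length of the covector be
$$|\mu|^2+\tau\langle\Lambda\mu,\mu\rangle,\qquad\Lambda=\begin{pmatrix}1&0&1\\0&-1&1\\1&1&0\end{pmatrix}.$$
Then $K=1+O(\tau)$. Along a unit speed geodesic we have $\mu_b=g(s_b,Y)$, $|\mu|=1+O(\tau)$, and Euler's equation
$$\dot\mu=\pm\tau\,\mu\times\Lambda\mu.\tag{2}$$
A drift of this kind, obtained by changing the metric on the rotation group, is also used in [J], where the idea is credited to Fang and Wu.

We write $h_*=dh(JY)$. On the round sphere $h_*=\mu_3$, which is constant along geodesics. Hence
$$h_*=\mu_3+O(\tau),\qquad\dot h_*=O(\tau),\qquad\ddot h_*=O(\tau).\tag{3}$$

Consider the bundle of quaternion algebras $\mathbf R\oplus TS^2\oplus\mathbf R$, in which $Y$, $JY$ and the generator of the last summand play the roles of $i,j,k$. Let $\mathcal V$ be the sum of $m$ copies of it, with the Levi-Civita connection $\nabla^0$. The bundle $\mathcal V$ is trivial, since $TS^2\oplus\mathbf R$ is trivial.

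A unit vector $Y$ identifies the fiber of $\mathcal V$ with $V$, and this identification is $\nabla^0$-parallel along the geodesic tangent to $Y$. All formulas below are written in it. Put
$$D=\operatorname{diag}(d_1,\dots,d_m),\quad d_a=2^a,\qquad S=D+\sum_{a<b}(e_{ab}+e_{ba}),\qquad T=\sum_{a<b}(e_{ab}-e_{ba}),$$
$$P_1=1+\delta(1+\kappa h)S+\vartheta\delta R_kT,\qquad P_2=1+\eta D .$$
The operators $P_1,P_2$ are symmetric, do not depend on $Y$, and commute with all $L_q$. We define the metric connection
$$\nabla=\nabla^0-A,\qquad A(Y)=\tfrac\varepsilon2\,(L_iP_1+3R_iP_2).\tag{4}$$

For a matrix function $B$ on the unit tangent bundle we then have
$$\langle B,E\rangle^{\displaystyle\cdot}=\langle\dot B+[B,A(Y)],E\rangle.\tag{5}$$
The commutators that we need are
$$[L_k,L_i]=2L_j,\quad[L_j,L_i]=-2L_k,\quad[R_k,R_i]=-2R_j,\quad[R_j,R_i]=2R_k,\quad[R_j,R_k]=-2R_i .$$

For a symmetric operator $\Sigma$ commuting with all $L_q$, put
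$$n(\Sigma)=(n_1,n_2,n_3)(\Sigma)=\left(\langle L_i\Sigma,E\rangle,\langle L_j\Sigma,E\rangle,\langle L_k\Sigma,E\rangle\right).$$
If $\Sigma$ is a real matrix, this is a linear function with values in $TS^2\oplus\mathbf R$.

The next proposition is the algebraic part of the argument.

**Proposition 4.** *There are no orthonormal $x,X\in V$ such that $E=x\wedge X$ satisfies all of the following:*

a) $n(e_{ab}+e_{ba})=n(R_i(e_{ab}-e_{ba}))=0$ *for all* $a<b$;

b) $n(D)=0$ *and* $n_2(1)=n_3(1)=0$;

c) $\langle L_kR_kT,E\rangle=\langle(L_jR_k-3L_kR_j)T,E\rangle=0$.

*Proof.* Regard $V$ as the complex space $\mathbf C^2\otimes\mathbf C^m$, with complex structure $I=R_i$. The operators $-IL_i,-IL_j,-IL_k$ form a basis of the traceless Hermitian operators on $\mathbf C^2$. Put
$$\xi=x+IX,\qquad\zeta=x-IX,\qquad\Theta=\xi\xi^*-\zeta\zeta^* .$$
For Hermitian $B$ we have $\langle IB,E\rangle=-\frac14\operatorname{tr}(B\Theta)$.

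The operator $\Theta$ has at most one positive and at most one negative eigenvalue. It is nonzero, for otherwise $\xi$ and $\zeta$ would differ by a unit factor and $x,X$ would be dependent over $\mathbf R$. If $m=1$, condition b) makes $\Theta$ scalar, which is impossible. So let $m\ge2$.

Write $\Theta$ in $2\times2$ blocks $\Theta_{ab}=U_a\sigma U_b^*$, where $U_a=(\xi_a,\zeta_a)$ and $\sigma=\operatorname{diag}(1,-1)$. Condition a) says that the off-diagonal blocks are scalar.

We claim that $\Theta$ is supported on two indices $a,b$. If all off-diagonal blocks vanish, this follows from $\operatorname{rank}\Theta\le2$. Suppose that $\Theta_{ab}\ne0$ for some $a\neq b$. Then $U_a$ and $U_b$ are invertible. If $U_c\ne0$ for a third index $c$, then $\Theta_{ac}$ is a nonzero scalar, so $U_c$ is a nonzero multiple of $U_b$. Then $\Theta_{bb}$ is a multiple of the scalar $\Theta_{bc}$. This is impossible, because $\Theta_{bb}$ is indefinite.

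Since $d_a\ne d_b$, condition b) shows that $n_2$ and $n_3$ vanish on $e_{aa}$ and on $e_{bb}$. Hence $\Theta$ commutes with $L_i$, and it splits as $\Theta^+\oplus\Theta^-$ on $V=\mathbf C^m\oplus j\mathbf C^m$. The equation $n_1(D)=0$ reads
$$\operatorname{tr}D(\Theta^+-\Theta^-)=0 .$$

If both $\Theta^\pm$ were nonzero, they would be semidefinite of opposite signs, contradicting this equation. So one of them vanishes, and the equation forces the other to have rank two. Therefore $x$ and $X$ are independent over $\mathbf C$, are supported on the indices $a,b$, and both lie in $\mathbf C^m$ or both lie in $j\mathbf C^m$.

For $v\in\mathbf C^m$ we have
$$L_kR_kv=-\bar v,\qquad(L_jR_k-3L_kR_j)v=4\bar vi,$$
$$L_kR_k(jv)=j\bar v,\qquad(L_jR_k-3L_kR_j)(jv)=-2j\bar vi .$$
So, up to nonzero factors, the two numbers in c) are the real and imaginary parts of the determinant of the complex coordinates of $x$ and $X$. This determinant is not zero, which contradicts c). ∎

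**Theorem 1.** *For every $m\ge1$ there are a metric $g$ on $S^2$ and a family of metrics $g_t$, $0<t<t_0$, on $S^2\times S^{4m-1}$ such that*

1) *each $g_t$ has positive sectional curvature;*

2) *the projection $(S^2\times S^{4m-1},g_t)\to(S^2,g)$ is a Riemannian submersion;*

3) *the diameters of the fibers tend to zero as $t\to0$.*

*The metric $g$ can be taken arbitrarily $C^\infty$-close to the round one.*

*Proof of Theorem 1.* We shall fix $\varepsilon$, then $\tau$, and show that for all small $\eta$ every stationary measure satisfies $\int Q\,d\nu>0$. Propositions 1 and 2 then give the theorem.

Suppose that along a sequence $\eta\to0$ there are stationary measures with $\int Q\,d\nu\le0$. We may assume $K\ge1/4$, so that
$$\|f\|\le2\|\dot f\|.\tag{6}$$

The letter $C$ denotes constants independent of $\tau$ and $\eta$. Until $\varepsilon$ is fixed, they are also independent of $\varepsilon$. The symbols $o(\delta)$ and $o(1)$ refer to $\eta\to0$ with $\varepsilon,\tau$ fixed. We write $\equiv$ for equality up to terms which are uniformly $o(\delta)$ together with their derivatives along the flow. Terms of order $\delta\eta$, $\delta^2$ and $\eta^3$ are of this kind.

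*First we derive a system of equations.* Put $q=(q_1,q_2,q_3)=\delta\,n(S)$, and
$$p=\langle L_k,E\rangle,\qquad r_l=\eta^l\langle R_kD^l,E\rangle\quad(l=0,1,2),\qquad G=\tfrac{\varepsilon\kappa}2(h_*q_1-\dot hq_2),$$
$$w=\vartheta\delta\langle L_kR_kT,E\rangle,\qquad\tilde w=\vartheta\delta\langle(L_iR_i+L_jR_j)T,E\rangle,\qquad z=\vartheta\delta\langle L_iR_iT,E\rangle .$$
The components of the column
$$u=(p,q_3,r_0,r_1,r_2,w,\tilde w,G)$$
do not change when the frame $(Y,JY)$ is rotated, so they are linear functions. The function $z$ depends on $Y$, and we treat it as an error term.

By (5),
$$\dot q_1\equiv0,\qquad\dot q_2\equiv-\varepsilon q_3,\qquad\dot q_3\equiv\varepsilon q_2,\qquad\dot z\equiv0,\tag{7}$$
$$\dot p=\varepsilon\langle L_jP_1,E\rangle,\qquad\dot r_0=-3\varepsilon\langle R_jP_2,E\rangle,\qquad\dot w\equiv\varepsilon\vartheta\delta\langle(L_jR_k-3L_kR_j)T,E\rangle.\tag{8}$$
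Differentiating once more, we get
$$\ddot p=\varepsilon\langle L_j\dot P_1,E\rangle-\varepsilon^2\langle L_kP_1^2,E\rangle+\tfrac32\varepsilon^2\langle L_j[P_1,R_iP_2],E\rangle,$$
$$\ddot r_0=-9\varepsilon^2\langle R_kP_2^2,E\rangle-\tfrac32\varepsilon^2\langle L_i[R_jP_2,P_1],E\rangle .$$
Here $[P_1,R_iP_2]\equiv-2\vartheta\delta R_jT$ and $[R_jP_2,P_1]\equiv-2\vartheta\delta R_iT$. The other components are computed in the same way, and we obtain
$$\begin{aligned}
\ddot p&\equiv-\varepsilon^2(p+2q_3+2w+3\tilde w)+3\varepsilon^2z+\varepsilon\kappa\dot hq_2-2\varepsilon^2\kappa hq_3,\\
\ddot q_3&\equiv-\varepsilon^2q_3,\\
\ddot r_0&\equiv-9\varepsilon^2(r_0+2r_1+r_2)+3\varepsilon^2z,\\
\ddot r_1&\equiv-9\varepsilon^2(r_1+2r_2),\\
\ddot r_2&\equiv-9\varepsilon^2r_2,\\
\ddot w&\equiv-\varepsilon^2(10w+6\tilde w)+6\varepsilon^2z,\\
\ddot{\tilde w}&\equiv-\varepsilon^2(6w+10\tilde w)+10\varepsilon^2z .
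\end{aligned}\tag{9}$$
By (3) and (7), $|\ddot G|\le C\kappa(\tau|q_1|+|q_2|+|q_3|)+o(\delta)$.

Put $\mathcal N=\|u\|+\varepsilon^{-1}\|\dot u\|$. By (7), $\|q_2\|+\|q_3\|\le\mathcal N+o(\delta)$. So the system has the form $\ddot u=\varepsilon^2Mu+\rho$, where $M$ is a numerical matrix whose last row is zero, and
$$\|\rho\|\le C\left(\kappa\tau\|q_1\|+\kappa\mathcal N+\|z\|\right)+o(\delta).\tag{10}$$

The eigenvalues of $M$ are $0,-1,-9,-4,-16$, and each eigenspace is a line. The nonzero coordinates of the eigenvectors are as follows.

| eigenvalue | eigenvector |
|---|---|
| $0$ | $G=1$ |
| $-1$ | $p=1$ |
| $-9$ | $r_0=1$ |
| $-4$ | $p=-\frac13,\ w=1,\ \tilde w=-1$ |
| $-16$ | $p=\frac13,\ w=\tilde w=1$ |

Put $\lambda=\frac12(p-r_0)$. The form $G-\lambda$ vanishes on none of these vectors, so Proposition 3 gives
$$\mathcal N\le C\left(\|G-\lambda\|+\varepsilon^{-2}\|\rho\|\right).\tag{11}$$

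*Now we use the inequality (6).* The operator $Z=\frac12(L_k-R_k)$ generates the rotation of the frame. The curvature of $\nabla^0$ is $-KZ$, and $[Z,A(Y)]=A(JY)$. Hence
$$\Omega=-KZ-(\nabla^0_YA)(JY)+(\nabla^0_{JY}A)(Y)+[A(Y),A(JY)].$$
Since $\lambda=\langle Z,E\rangle$, formula (5) gives
$$\ddot\lambda=\langle(\nabla^0_YA)(JY)-[A(Y),A(JY)],E\rangle .$$
Therefore $f=-K\lambda-\ddot\lambda+\frac{\varepsilon\kappa}2h_*q_1$. Substituting (9), we find
$$f\equiv G-K\lambda+\varepsilon^2\ell(u)+\varepsilon^2\kappa hq_3,$$
where $\ell$ is a numerical linear form. It follows that
$$\|f-(G-\lambda)\|+\|\dot f\|\le C(\varepsilon+\tau)\mathcal N+o(\delta).$$

By (6), $\|G-\lambda\|\le C(\varepsilon+\tau)\mathcal N+o(\delta)$. We now fix $\varepsilon$ so small that for $\tau\le\varepsilon$ this term is absorbed in (11). For small $\tau$ the term $\kappa\mathcal N$ in (10) is absorbed as well, and we get
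$$\mathcal N\le C\left(\kappa\tau\|q_1\|+\|z\|\right)+o(\delta).\tag{12}$$

*Next we estimate $q_1$.* The function $G$ controls only $\mu_3q_1$. To remove the factor $\mu_3$ we use that the base is not round.

Let $\partial$ be the derivative along the vector field $\mu\times\Lambda\mu$ on $\mathbf R^3$. On the plane $\mu_3=0$ we have
$$\partial\mu_1=\mu_2(\mu_1+\mu_2),\qquad\partial\mu_2=-\mu_1(\mu_1+\mu_2),\qquad\partial\mu_3=-2\mu_1\mu_2 .$$
So on this plane $\partial^2(\mu_3^2)=8\mu_1^2\mu_2^2$. On the two coordinate axes, where this vanishes, $\partial^2\big(\mu_3(\mu_1-\mu_2)\big)=2|\mu|^4$.

Consequently, for a large constant $C_0$, the quadratic form $F=C_0\mu_3^2+\mu_3(\mu_1-\mu_2)$ has $\partial^2F>0$ on this plane away from the origin. By compactness there is $c_0>0$ such that
$$\partial^2F\ge c_0-C\mu_3^2\qquad\text{for }\tfrac12\le|\mu|\le2.\tag{13}$$

Define $v\in\mathbf R^3$ by $v_b=g(s_b,\,q_1Y+q_2JY)$. Its components are linear functions, so $F(v)$ is a quadratic function. By (7), the functions $v,\dot v,\ddot v$ differ from $q_1\mu,\,q_1\dot\mu,\,q_1\ddot\mu$ by at most $C(|q_2|+|q_3|)+o(\delta)$.

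Now stationarity applied to $F(v)$, together with (2) and (13), gives
$$\tau^2\left(c_0\|q_1\|^2-C\|\mu_3q_1\|^2\right)\le C\left(\|q_1\|+\mathcal N+o(\delta)\right)\left(\mathcal N+o(\delta)\right).$$
Hence
$$\|q_1\|\le C\|\mu_3q_1\|+C\tau^{-2}\mathcal N+o(\delta).$$
By (3) and the definition of $G$,
$$\kappa\|\mu_3q_1\|\le C\mathcal N+C\kappa\tau\|q_1\|+o(\delta).$$
Since $\kappa=\tau^2$, for small $\tau$ we obtain $\kappa\|q_1\|\le C\mathcal N+o(\delta)$. Inserting this in (12), we conclude that for small $\tau$
$$\mathcal N\le C\|z\|+o(\delta),\qquad\|q\|\le C\tau^{-2}\mathcal N+o(\delta).\tag{14}$$

*It remains to estimate $z$.* Here we use Proposition 3 again, on a much slower time scale. On $TS^2\oplus\mathbf R$ take the metric connection
$$n'=(\dot n_1,\ \dot n_2+\varepsilon n_3,\ \dot n_3-\varepsilon n_2).$$
It cancels the contribution of the term $\frac\varepsilon2L_i$ of (4). Put $\omega=3\varepsilon\eta/2$. For a real symmetric matrix $\Sigma$, formula (5) gives
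$$n(\Sigma)'=\omega\,n(R_i[\Sigma,D])+O(\delta),\qquad n(\Sigma)''=-\omega^2\,n([[\Sigma,D],D])+O(\delta).$$

The matrices $D$ and $e_{ab}+e_{ba}$ are eigenvectors of the map $\Sigma\mapsto[[\Sigma,D],D]$. Their eigenvalues $0$ and $(2^b-2^a)^2$ are pairwise distinct, and the sum of these matrices is $S$. Since $\delta/\omega^2\to0$, Proposition 3 yields
$$\|n(D)\|+\sum_{a<b}\Big(\|n(e_{ab}+e_{ba})\|+\|n(R_i(e_{ab}-e_{ba}))\|\Big)\le C\|n(S)\|+o(1).\tag{15}$$

But $z=\vartheta\delta\,n_1(R_iT)$ and $q=\delta\,n(S)$. Hence $\|z\|\le C\tau^3\|q\|+o(\delta)$, and (14) gives
$$\mathcal N\le C\tau\mathcal N+o(\delta).$$
We now fix $\tau$ small enough for this term, and all the previous ones, to be absorbed. Then
$$\mathcal N=o(\delta),\qquad\|q\|=o(\delta).$$

Thus $\|n(S)\|\to0$, and the left side of (15) tends to zero. By (8), the smallness of $p$ and $\dot p$ shows that $n_3(1)$ and $n_2(1)$ tend to zero in $L^2(\nu)$. Likewise, the smallness of $w$ and $\dot w$ shows that both functions in c) of Proposition 4 tend to zero in $L^2(\nu)$.

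So all the functions listed in Proposition 4 tend to zero in $L^2(\nu)$. By that proposition and compactness, the sum of their squares has a positive lower bound on $\mathcal X$ which does not depend on $\eta$. As each $\nu$ is a probability measure, this is a contradiction. The proof of Theorem 1 is complete. ∎

**Corollary.** *There is no function $\varphi$ such that $\dim F\le\varphi(\dim B)$ for all Riemannian submersions of closed positively curved manifolds onto bases of positive dimension. In every dimension $4m+1\geq5$ there is a sequence of closed simply connected positively curved manifolds converging in the Gromov–Hausdorff sense to the round $S^2$.*

We now return to the series proposed in [Ta]. It consists of closed positively curved manifolds $\Gamma_k$ which fiber over $\mathbf CP^{2k}$ with fiber $\mathbf RP^{2k+1}$ and have $H^{2k+2}(\Gamma_k)=\mathbf Z_{2k+1}$, starting with $\Gamma_1=W^7$ and $\Gamma_2=B^{13}$. The strong form of the conjecture asks that each $\Gamma_k$ be totally geodesic in the next. Wilking's connectedness theorem [W], which appeared later, rules this out at the first new step.

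**Theorem 2.** *For $k\ge2$ there is no totally geodesic embedding $\Gamma_k\to\Gamma_{k+1}$, whatever positively curved metrics are chosen. In particular, no positively curved $\mathbf RP^7$-bundle over $\mathbf CP^6$ contains $B^{13}$ as a totally geodesic submanifold.*

*Proof of Theorem 2.* Wilking's theorem states that the inclusion of a closed totally geodesic submanifold of codimension $c$ in a closed positively curved $n$-manifold is $(n-2c+1)$-connected. Here $n=6k+7$ and $c=6$, so the inclusion would be $(6k-4)$-connected. As $2k+2<6k-4$, it would induce an isomorphism on $H^{2k+2}(\,\cdot\,;\mathbf Q)$.

This group vanishes for $\Gamma_k$. For $\Gamma_{k+1}$ it equals $H^{2k+2}(\mathbf CP^{2k+2};\mathbf Q)=\mathbf Q$, because the fiber is a rational homology sphere of dimension $2k+3$. ∎

Theorem 1 shows that positively curved bundles with large fibers need not be fat, so fatness is no reason to exclude the individual spaces $\Gamma_k$. This suggests the following.

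**Question.** *For which $n\ge2$ are there positively curved Riemannian submersions over $\mathbf CP^n$ with fibers of arbitrarily large dimension? Do the bundles $\Gamma_k$, $k\ge3$, carry such submersion metrics with small fibers?*

**Final remarks.**

1) The holonomy of our submersions lies in the compact group $SO(4m)$, although the fibers are not totally geodesic. The base metric depends on $m$, and the proof gives no useful estimate for the pinching. So it says nothing about the dimension-independent pinching asked for in [Ta].

2) The base in Theorem 1 cannot be replaced by one of odd dimension within this method. The analogue of the strict inequality in Proposition 1 never holds over such a base [T2, Proposition 10.1].
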